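\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\re}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[From Sobolev Inequality to Poincar\'e and Harnack]{From Sobolev Inequality to Poincar\'e and Harnack}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For an arbitrary system of Lipschitz vector fields with continuous control distance, a weak Sobolev inequality on small control balls, with any one exponent, is shown to imply the $L^1$ Poincar\'e inequality. The Sobolev inequality is therefore equivalent to the relative isoperimetric inequality and to the parabolic Harnack inequality.
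\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec:intro}

Let $X=(X_1,\dots,X_m)$ be locally Lipschitz vector fields on an open set $\Omega\subset\rn$. Write $|Xu|:=(\sum_i|X_iu|^2)^{1/2}$ and $X_a:=\sum_i a_iX_i$ for $a\in\re^m$. The \emph{control distance} $d(x,y)$ is the infimum of the times in which a solution of $\dot z=X_{a(t)}(z)$, with $a$ measurable and $|a|\le1$, can travel from $x$ to $y$. We make the customary assumption that $d$ is finite and induces the Euclidean topology. Its balls are $B(y,R):=\{x:d(x,y)<R\}$, and $\lambda B(y,R):=B(y,\lambda R)$. Integrals, the volume $|B|$ and the average $u_B$ refer to Lebesgue measure. Unless a metric is named, Lipschitz is meant in the Euclidean sense.

\begin{definition}
A property holds \emph{on small balls} if for each compact $K\subset\Omega$ there is $R_K>0$ such that it holds for all $B(y,R)$ with $y\in K$ and $0<R\le R_K$. For $1\le p<\infty$ and $1<\sigma<\infty$, the pair $(\Omega,X)$ satisfies the \emph{weak $(p\sigma,p)$-Sobolev inequality} with constant $C_S$ if, on small balls $B=B(y,R)$,
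\begin{equation}\label{Sob}
\left(\frac1{|B|}\int_B|\varphi|^{p\sigma}\right)^{\frac1{p\sigma}}\le C_SR\left(\frac1{|B|}\int_B|X\varphi|^p\right)^{\frac1p}+C_S\left(\frac1{|B|}\int_B|\varphi|^p\right)^{\frac1p}
\end{equation}
for all $\varphi$ in the class $C^{0,1}_c(B)$ of Lipschitz functions with compact support in $B$.
\end{definition}

Korobenko, Maldonado and Rios \cite{KMR} showed that \eqref{Sob} forces the doubling property $|2B|\le C|B|$. We prove that it also forces the other two hypotheses on which the regularity theory of subelliptic equations rests.

\begin{theorem}\label{thm:main}
Let $(\Omega,X)$ satisfy the weak $(p\sigma,p)$-Sobolev inequality with constant $C_S$, for some $1\le p<\infty$ and $1<\sigma<\infty$. Then there are $C_P,I\ge1$, determined by $n$, $p$, $\sigma$ and $C_S$, such that on small balls $B=B(y,R)$
\begin{equation}\label{Poin}
\int_B|u-u_B|\le C_PR\int_B|Xu|\qquad\text{for every Lipschitz }u,
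\end{equation}
and
\begin{equation}\label{FP}
\{x:|x-y|\le R^I\}\subset B.
\end{equation}
\end{theorem}

The exponent in \eqref{Poin} is $1$, however large $p$ may be. In Section \ref{sec:further} we deduce that the Sobolev inequalities for different $p$, the Poincar\'e inequalities for different $p$ together with doubling, the relative isoperimetric inequality and the parabolic Harnack inequality all express one and the same condition on $X$. We also show that the theorem fails for H\"older vector fields of any order less than one, and that \eqref{Sob} cannot be replaced by doubling.

\begin{remark}
Sawyer and Wheeden \cite{SW} derive H\"older continuity for subelliptic equations with rough coefficients from a list of hypotheses; see also \cite{MRW}. Apart from the existence of cut-off functions, which is automatic in the present setting, the list consists of
\begin{enumerate}[(I)]
\item the doubling property;
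\item the containment condition \eqref{FP} of Fefferman and Phong \cite{FP};
\item a Sobolev inequality;
\item a Poincar\'e inequality.
\end{enumerate}
By work of Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC}, extended in \cite{GN1,HK,St}, conditions (I) and (IV) imply (III). The implication from (III) to (I) is the result of \cite{KMR}, refined in \cite{AH}. By Theorem \ref{thm:main}, for Lipschitz vector fields the whole list reduces to (III).

No such statement holds in general metric measure spaces. On the real line, the weight $|t|^a$, $a>0$, admits weak Sobolev inequalities for all $p$, but it admits a $p$-Poincar\'e inequality only for $p>1+a$. The same example shows that the theorem of Keith and Zhong \cite{KZ}, which lowers the exponent of a Poincar\'e inequality slightly, cannot in general reach the exponent $1$.

For vector fields, Poincar\'e inequalities have been obtained from information on their structure. This includes H\"ormander's condition for smooth fields \cite{J} and its nonsmooth versions \cite{BBP,MM}, diagonal form \cite{FL,SW}, and the representation of balls by almost exponential maps \cite{LM}, recently adapted in \cite{EL}. In the theory of general Lipschitz fields \cite{FSS,GN1,HK} the Poincar\'e inequality is an axiom. Theorem \ref{thm:main} involves no commutators and no structural assumption.
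\end{remark}

\subsection{The method}
We add to $X$ the fields $\kappa\partial_1,\dots,\kappa\partial_n$ and prove \eqref{Poin} uniformly in $\kappa>0$. On a ball of radius $r$, each step of an induction lowers $\kappa$ by a factor of about $r^{1/2}$. By \eqref{FP}, boundedly many steps suffice.

A step relies on the fact that flows of duration $r$ are translations up to a relative error $O(r)$. A topological argument turns this into approximate convexity of the part of a control ball that lies near its center. That part determines an ellipsoid, and once constant fields along the axes of the ellipsoid are added, the Poincar\'e inequality follows from the previous step. Using the enlarged system, we replace a function whose gradient is small in $L^1$ by one whose gradient is small in $L^p$. The Sobolev inequality forces this new function to concentrate near finitely many values. It is then almost constant in the added directions too, and hence almost constant.

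\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Notation and standard facts}
A constant is \emph{structural} if it depends only on $n,p,\sigma,C_S$. The letter $C$ denotes structural constants unless a further dependence is indicated. The closed Euclidean unit ball is $D$.

Fix a bounded open set $U$ with $\overline U\subset\Omega$. It is enough to treat centers in compact subsets of $U$. We multiply $X$ by a cut-off function equal to $1$ near $\overline U$, which does not affect small balls centered near $\overline U$. Inequalities \eqref{Sob} and \eqref{Poin} are invariant under multiplication of $X$ by a constant and under dilations of $\rn$, and \eqref{FP} survives these operations if $I$ is increased by $1$. So we may assume that for $|a|\le1$ the field $X_a$ is $1$-Lipschitz on $\rn$ and bounded by $1$.

For a system $Z$ of vector fields we write $d_Z$ and $B_Z$ for its distance and its balls. If $P$ is a symmetric positive definite matrix, $Z^P$ is the system obtained by appending the columns of $P$ as constant fields. Thus
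\[
|Z^Pu|^2=|Zu|^2+|P\nabla u|^2 .
\]
Put $e(P):=\|P\|\,\|P^{-1}\|$, and $X^\kappa:=X^{\kappa\,\mathrm{Id}}$ for $0<\kappa\le1$. The only systems used below are $X$, $X^\kappa$ and $(X^\kappa)^P$ with $\|P\|\le1$.

Let $\calG_Z(s)$ be the set of flow maps $g:\rn\to\rn$ of the equations $\dot z=Z_{a(t)}(z)$, $|a|\le1$, over times at most $s$. It is closed under inversion, and $\calG_Z(s)\calG_Z(t)\subset\calG_Z(s+t)$. Its elements move every point a $d_Z$-distance at most $s$. If $d_Z(y,z)<s$, one of them maps $y$ to $z$. For $s\le1/2$, Gronwall's inequality shows that every $g\in\calG_Z(s)$ is $2$-bi-Lipschitz and satisfies
\begin{equation}\label{neartrans}
|g(y)-g(z)-(y-z)|\le2s|y-z|.
\end{equation}
In the coordinates $P^{-1}x$ the fields $Z_a$, $|a|\le1$, are $e(P)$-Lipschitz. Gronwall's inequality in these coordinates gives
\begin{equation}\label{thick}
B_{Z^P}(y,s)\subset B_Z(y,s)+2sPD\qquad\text{if }e(P)s\le1/2 .
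\end{equation}
For $k\in C_c^\infty(\rn)$, integration by parts gives Friedrichs' commutator identity
\begin{align}\label{comm}
Z_a(k*u)(z)&=\int k(z-w)\,(Z_au+u\dv Z_a)(w)\,dw\\\nonumber
&\quad+\int(Z_a(z)-Z_a(w))\cdot\nabla k(z-w)\,u(w)\,dw .
\end{align}

For $y$ near $\overline U$ and small $0<s<t$ there is a cut-off $\eta\in C_c^{0,1}(B_Z(y,t))$ with $0\le\eta\le1$, $\eta=1$ on $B_Z(y,s)$ and $|Z\eta|\le4/(t-s)$. Indeed, $|Zd_Z(y,\cdot)|\le1$ in the weak sense \cite{FSS,GN2}, and one mollifies a piecewise linear function $u$ of $d_Z(y,\cdot)$. By \eqref{comm} applied to $u-u(z)$, the error in the gradient bound tends to zero uniformly.

We say that $B=B_Z(y,s)$ \emph{has Poincar\'e constant $K$} if
\[
\inf_{c\in\re}\int_B|u-c|\le Ks\int_B|Zu|\qquad\text{for every Lipschitz }u.
\]
We shall use the following outcome of Jerison's Whitney covering argument \cite{J}; see also \cite{GN1} and \cite[Section 9]{HK}.

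\begin{lemma}\label{lem:Jerison}
Let $B=B_Z(x,r)$, and let the doubling property hold for balls centered in $B$ whose radii are at most a fixed multiple of $r$. Suppose that
\[
\inf_c\int_{B_Z(y,s)}|u-c|\le Ks\int_{B_Z(y,\lambda s)}|Zu|
\]
for all $y\in B$, $s\le r$ and Lipschitz $u$. Then $B$ has Poincar\'e constant $CK$, where $C$ depends only on $\lambda$ and the doubling constant.
\end{lemma}

\subsection{What the Sobolev inequality provides}
By H\"older's inequality, \eqref{Sob} implies for $Z=X$ and $\nu=1-1/\sigma$ the Faber--Krahn inequality
\begin{equation}\label{FK}
\int|\varphi|^p\le C_F\left(\frac{|\{\varphi\ne0\}|}{|B|}\right)^\nu\int\big(r^p|Z\varphi|^p+|\varphi|^p\big)\qquad\forall\varphi\in C_c^{0,1}(B),
\end{equation}
where $B$ is a $Z$-ball of radius $r$. The next lemma is the iteration of \cite{KMR}, combined with De Giorgi's truncation of levels.

\begin{lemma}\label{lem:DG}
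There is $c_0=c_0(p,\nu,C_F)\in(0,1)$ with the following property. Let $B=B_Z(x,r)$ and let \eqref{FK} hold on $2B$. If $u$ is Lipschitz and $|\{u>0\}\cap B|\le c_0|2B|$, then
\[
|\{u\ge1\}\cap\tfrac12B|\le r^p\int_B|Zu|^p.
\]
In particular, $|B|>c_0|2B|$.
\end{lemma}

\begin{proof}
For $i\ge0$ let $B_i:=\frac12(1+2^{-i})B$, $t_i:=1-2^{-i}$, and
\[
a_i:=\frac{|\{u>t_i\}\cap B_i|}{|2B|},\qquad E:=\frac{r^p}{|2B|}\int_B|Zu|^p .
\]
Let $\eta_i$ be a cut-off for $B_{i+1}\subset B_i$. Applying \eqref{FK} to $\eta_i\min\{1,2^{i+1}(u-t_i)^+\}$ gives $a_{i+1}\le C2^{ip}a_i^\nu(E+a_i)$. If $a_i\ge E$ for all $i$, then $a_{i+1}\le 2C2^{ip}a_i^{1+\nu}$, so that $a_i\to0$ when $c_0$ is small. In any case $\inf_ia_i\le E$, which proves the first claim. The second follows by taking $u\equiv1$.
\end{proof}

\begin{lemma}\label{lem:inherit}
Let $e(P)s\le1/4$ and $B^P:=B_{Z^P}(x,s)$. Suppose that \eqref{FK} holds on all $Z$-balls with center in $B^P$ and radius at most $16s$. Then \eqref{FK} holds for $Z^P$ on $B^P$, with constants depending only on $n,p,\nu,C_F$.
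\end{lemma}

\begin{proof}
Change variables so that $P=\mathrm{Id}$. The maps in $\calG_Z(2s)$ are still $2$-bi-Lipschitz. Let $\varphi\in C_c^{0,1}(B^P)$ and $|\{\varphi\ne0\}|=a|B^P|$ with $0<a\le1$. Take a maximal $s$-separated set $\{y_i\}$ in $(B^P,d_Z)$ and put $B_i:=B_Z(y_i,s)$. These balls cover $B^P$. By doubling (Lemma \ref{lem:DG}) the balls $2B_i$ have bounded overlap.

Call $i$ \emph{light} if $|\{\varphi\ne0\}\cap2B_i|\le a^{1/2}|2B_i|$, and \emph{heavy} otherwise. For light $i$, inequality \eqref{FK} on $2B_i$, applied to $\varphi$ times a cut-off, gives
\begin{equation}\label{light}
\int_{B_i}|\varphi|^p\le Ca^{\nu/2}\int_{2B_i}\big(s^p|Z\varphi|^p+|\varphi|^p\big).
\end{equation}
Let $V$ and $V'$ be the unions over heavy $i$ of $B_i$ and of $3B_i$. Then $|V'|\le Ca^{1/2}|B^P|$.

Choose a maximal set $w_1,\dots,w_N\in B_Z(x,s)$ with mutual Euclidean distances greater than $20s$. By \eqref{thick}, $|B^P|\le CNs^n$. Let $D'$ be a Euclidean ball of radius $s$ that meets $B^P$. Again by \eqref{thick}, $D'\subset w+4sD$ for some $w\in B_Z(x,s)$. Pick $g_j\in\calG_Z(2s)$ with $g_j(w)=w_j$. The sets $g_j(V\cap D')\subset V'\cap(w_j+8sD)$ are disjoint. Hence $N|V\cap D'|\le2^n|V'|$, and so $|V\cap D'|\le Ca^{1/2}|D'|$. H\"older's inequality and the Euclidean embedding $W^{1,p}(D')\subset L^{p(n+1)/n}(D')$ now give
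\[
\int_{V\cap D'}|\varphi|^p\le Ca^{\frac1{2(n+1)}}\int_{D'}\big(s^p|\nabla\varphi|^p+|\varphi|^p\big).
\]
Sum this over a cover of $B^P$ by such balls $D'$ with bounded overlap, and add the sum of \eqref{light} over light $i$.
\end{proof}

\noindent\textbf{Convention.} From now on all balls have centers close to $\overline U$ and small radii. For the system $(X^\kappa)^P$, the product of the radius and $e(P)$ is small as well. Applying Lemma \ref{lem:inherit} at most twice, we see that Lemma \ref{lem:DG} holds for all these balls with a single structural constant $c_0$. In particular they have doubling constant $1/c_0$. Neither $c_0$ nor the required smallness depends on $\kappa$.

\medskip

A similar count compares Euclidean slices of balls. It is an analogue of the orbit--stabilizer estimates for sets of small doubling in groups; see \cite{He}.

\begin{lemma}\label{lem:slice}
For $0<s\le t\le1/4$, $\Delta>0$ and $x\in\rn$,
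\[
|B_Z(y,t)\cap(x+\Delta D)|\le C(n)\,\frac{|B_Z(y,3t)|}{|B_Z(y,s)|}\,|B_Z(y,2s)\cap(y+\Delta D)|.
\]
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_N\in B_Z(y,s)$ be a maximal set with mutual Euclidean distances greater than $8\Delta$. Let $V$ be the set on the left, which we may assume nonempty. Send one point of $V$ to each $w_j$ by a map in $\calG_Z(2t)$. The images of $V$ are disjoint subsets of $B_Z(y,3t)$, so $N|V|\le2^n|B_Z(y,3t)|$.

On the other hand, $B_Z(y,s)$ is covered by $C(n)N$ Euclidean balls of radius $\Delta/4$. One of them meets it in a set $V'$ with $|V'|\ge|B_Z(y,s)|/(C(n)N)$. A map in $\calG_Z(s)$ that sends a point of $V'$ to $y$ sends $V'$ into $B_Z(y,2s)\cap(y+\Delta D)$. Eliminating $N$ finishes the proof.
\end{proof}

\subsection{The shape of control balls}
Fix $y$ and write $h(g):=g(y)-y$. A \emph{path in $\calG_Z(\ell)$} is a family $g_t\in\calG_Z(\ell)$, $0\le t\le1$, for which $g_t(z)$ is continuous in $(t,z)$. Inverses and products of paths are again paths. By \eqref{neartrans}, for $g,g'\in\calG_Z(\ell)$ and $\ell\le1/2$,
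\begin{equation}\label{additive}
|h(gg')-h(g)-h(g')|\le2\ell|h(g')|,\qquad|h(g^{-1})+h(g)|\le2\ell|h(g)|.
\end{equation}
The following lemma uses only the Lipschitz continuity of the fields.

\begin{lemma}\label{lem:straight}
For every integer $J\ge1$ there is $A=A(n,J)$ with the following property. Let $Z$ be $X$ or $X^\kappa$, let $s\le1/A$ and $g\in\calG_Z(s)$, and put $v:=h(g)$. Then there is a path $g_t$ in $\calG_Z(As)$ from the identity to $g$ such that, for all $t$,
\[
|h(g_t)|\le A(|v|+s^J),\qquad\dist(h(g_t),\re v)\le As(|v|+s^J).
\]
\end{lemma}

\begin{proof}
Suppose that $g_t$ is a path in $\calG_Z(\ell)$ from the identity to $g$, with $\ell$ small and $|h(g_t)|\le M$, $M>0$. Let $\xi$ be a unit vector. We modify the path so as to reduce its displacement in the direction $\xi$.

Choose a continuous piecewise linear $\psi:[0,1]\to\re$, with no constant pieces, such that $\psi(0)=\psi(1)=0$ and
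\[
|\psi(t)-h(g_t)\cdot\xi|\le|v\cdot\xi|+\ell M .
\]
Let $t'<t''$ be two consecutive points of its finite zero set. By the mountain climbing theorem \cite{W}, two walkers can descend from a maximum point of $|\psi|$ on $[t',t'']$ to the two endpoints while staying at equal heights. That is, there are continuous $\alpha_1,\alpha_2:[0,1]\to[t',t'']$ with
\[
\alpha_1(0)=\alpha_2(0),\qquad\alpha_1(1)=t',\qquad\alpha_2(1)=t'',\qquad\psi\circ\alpha_1=\psi\circ\alpha_2 .
\]
Then $\tau\mapsto g_{\alpha_2(\tau)}g_{\alpha_1(\tau)}^{-1}g_{t'}$ is a path in $\calG_Z(3\ell)$ from $g_{t'}$ to $g_{t''}$. Running through these paths one after another gives a path $\tilde g_t$ in $\calG_Z(3\ell)$ from the identity to $g$. By \eqref{additive},
\[
h\big(g_{\alpha_2}g_{\alpha_1}^{-1}g_{t'}\big)=h(g_{\alpha_2})-h(g_{\alpha_1})+h(g_{t'})+O(\ell M),
\]
while $\psi(\alpha_2)-\psi(\alpha_1)+\psi(t')=0$. Therefore, for every unit vector $\xi'$,
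\[
|h(\tilde g_t)\cdot\xi|\le3|v\cdot\xi|+C\ell M,\qquad|h(\tilde g_t)\cdot\xi'|\le3\sup_\tau|h(g_\tau)\cdot\xi'|+C\ell M .
\]

Let $\xi_1,\dots,\xi_n$ be an orthonormal basis with $v\in\re\xi_n$, and perform this modification for each $\xi_i$ in turn. One such round yields a path $\hat g_t$ in $\calG_Z(3^n\ell)$ with
\[
|h(\hat g_t)|\le C(n)(|v|+\ell M),\qquad\dist(h(\hat g_t),\re v)\le C(n)\ell M .
\]
Start from the flow that defines $g$, for which $\ell=s$ and $M=2s$. After $J-1$ rounds we have $M\le C(n,J)(|v|+s^J)$. One more round proves the lemma.
\end{proof}

The first application is the containment condition.

\begin{proposition}\label{prop:FP}
There is a structural integer $I$ such that $y+R^ID\subset B_X(y,R)$ for all $y\in\overline U$ and all sufficiently small $R$, uniformly in $y$.
\end{proposition}

\begin{proof}
By doubling and compactness there is a structural $q$ such that $|B_X(y,s)|\ge s^q$ for all $y\in\overline U$ and all small $s$. Fix an integer $I>2q$. Put $\omega:=s^{1/2}$ and
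\[
S_i:=\{v:|v|\le4\omega^i,\ y+v\in B_X(y,2s)\},\qquad0\le i<I.
\]
Suppose that each $S_i$ lies within distance $\omega^{i+1}$ of a linear hyperplane. The intersection of $B_X(y,s)$ with a Euclidean ball of radius $\omega^i$ is sent into $y+S_i$ by a $2$-bi-Lipschitz map in $\calG_X(s)$. It can therefore be covered by $C\omega^{1-n}$ Euclidean balls of radius $\omega^{i+1}$. Starting from $B_X(y,s)\subset y+D$ and iterating, we get $|B_X(y,s)|\le C\omega^I<s^q$ for small $s$. This is a contradiction.

So some $S_i$ is not within distance $\omega\delta$ of any linear hyperplane, where $\delta:=\omega^i$. Choose $v_1,\dots,v_n\in S_i$ so that $|\det(v_1,\dots,v_n)|$ is at least half of its supremum over $S_i^n$. Each $v_k$ then has distance at least $\omega\delta/2$ from the span of the others. Hence the coordinate functionals of this basis have norm at most $2/(\omega\delta)$.

Lemma \ref{lem:straight} with $J=I$ gives paths $g^k_t$ in $\calG_X(Cs)$, starting at the identity, with
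\[
h(g_1^k)=v_k,\qquad|h(g^k_t)|\le C\delta,\qquad\dist(h(g^k_t),\re v_k)\le Cs\delta .
\]
Set $g^k_{-t}:=(g^k_t)^{-1}$. On $[-1,1]^n$ consider the continuous map
\[
\Phi(t):=h(g^1_{t_1}\cdots g^n_{t_n})=\sum_kh(g^k_{t_k})+O(s\delta).
\]
On the face $t_k=\pm1$, the $k$th coordinate of $\Phi$ in the basis $(v_k)$ is $\pm1+O(s/\omega)$, and $s/\omega=s^{1/2}$. By the Poincar\'e--Miranda theorem, for small $s$ the image of $\Phi$ contains every vector whose coordinates lie in $[-1/2,1/2]$. In particular it contains $(\omega\delta/4)D$. Thus $y+\frac14s^{I/2}D\subset B_X(y,Cs)$, and we take $s=R/C$.
\end{proof}

The second application is a convexity property of $Z=X^\kappa$. Put $N_y(v):=d_Z(y,y+v)$. Translation by a vector of length at most $\kappa$ changes the fields $X_a$, $|a|\le1$, by at most $\kappa$, and the constant fields can compensate for this. Such a translation is therefore $2$-Lipschitz for $d_Z$. Consequently, if $v$ and all partial sums of $\sum_iv_i$ have length at most $\kappa$, then
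\begin{equation}\label{subadd}
\begin{gathered}
N_y(-v)\le2N_y(v),\qquad N_y\Big(\sum_iv_i\Big)\le2\sum_iN_y(v_i),\\
N_{y'}(v)\le N_y(v)+3d_Z(y,y').
\end{gathered}
\end{equation}
Define the symmetric convex body
\[
T(y,s,\Delta):=\operatorname{conv}\{\pm v:|v|\le\Delta,\ N_y(v)\le s\}.
\]

\begin{lemma}\label{lem:convex}
For every integer $J\ge1$ there is $A=A(n,J)\ge1$ such that, if $s\le1/A$, $s^J\le\kappa$ and $\Delta\le\kappa$, then $N_y\le As$ on $T(y,s,\Delta)$.
\end{lemma}

\begin{proof}
Here constants depend on $n$ and $J$. Let $|v|\le\kappa$, $N_y(v)\le2s$ and $0\le t\le1$. Apply Lemma \ref{lem:straight} to some $g\in\calG_Z(3s)$ with $h(g)=v$. By the intermediate value theorem, the resulting path contains a map $g'\in\calG_Z(Cs)$ with $|h(g')-tv|\le Cs\kappa$. The constant fields cover this error in time $Cs$, so $N_y(tv)\le Cs$.

By Carath\'eodory's theorem and \eqref{subadd}, every point of $T(y,s,\Delta)$ is a convex combination $\sum_{i=0}^nt_iv_i$ of such vectors. The partial sums have length at most $\kappa$, so \eqref{subadd} completes the proof.
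\end{proof}

\subsection{Transferring the Poincar\'e inequality}
The next lemma passes from a large regularization parameter to a smaller one. Its hypothesis says that the Euclidean slices of a ball can be crossed by the added constant fields alone.

\begin{lemma}\label{lem:transfer}
Let $W:=(X^\kappa)^P$ and $Y:=X^{\kappa_1}$, where $\max\{\kappa,\|P\|\}\le\kappa_1\le1$. Let $B=B_W(y,s)$ with $s\le1/4$. Suppose that $B^Y:=B_Y(y,2s)$ has Poincar\'e constant $K$ and that, for some $H\ge1$,
\begin{equation}\label{fibre}
w,w'\in5B,\quad|w-w'|\le12\kappa_1s\quad\Longrightarrow\quad w'-w\in HsPD .
\end{equation}
Then, for every Lipschitz $u$,
\[
\inf_c\int_B|u-c|\le C(n,H,K)\,s\int_{(5+H)B}|Wu| .
\]
\end{lemma}

\begin{proof}
Constants in this proof depend on $n,H,K$. Put $\delta:=\kappa_1s$ and $E:=sPD\subset\delta D$. Take a smooth $k$ with $0\le k\le1$, $k=1$ on $5\delta D$, support in $6\delta D$ and $|\nabla k|\le2/\delta$. Let $\eta$ be a cut-off for $3B\subset5B$, and define
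\[
F:=\frac{k*(\eta u)}{k*\eta}.
\]
If $z\in B^Y$, then by \eqref{thick} there is $z_0\in B_X(y,2s)$ with $|z-z_0|\le4\delta$. Since $z_0+E\subset3B\cap(z+5\delta D)$, we have $k*\eta\ge|E|$ on $B^Y$. In particular $F$ is smooth near the closure of $B^Y$. Set
\[
\Sigma_z:=5B\cap(z+6\delta D),\qquad\Theta(w):=\frac1{|E|}\int_{HE}|u(w+v)-u(w)|\,dv .
\]
By \eqref{fibre}, for $z\in B^Y$ and $w\in\Sigma_z$,
\begin{equation}\label{Theta}
|\Sigma_z|\le H^n|E|,\qquad|u(w)-F(z)|\le\Theta(w).
\end{equation}
Integration along segments gives
\begin{equation}\label{Theta2}
\int_{5B}\Theta\le H^{n+1}\mathcal E,\qquad\text{where }\ \mathcal E:=s\int_{(5+H)B}|Wu| .
\end{equation}

Fix $z\in B^Y$. Then $(k*\eta)(z)\nabla F(z)$ is the gradient at $z$ of $k*(\eta(u-F(z)))$, with $F(z)$ regarded as a constant. We estimate the derivatives of this convolution along $X_a$ by \eqref{comm}, and those along $\kappa_1\partial_i$ by $\kappa_1s|\nabla k|\le2$. Together with \eqref{Theta} this gives
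\[
s|YF(z)|\le\frac C{|E|}\int_{\Sigma_z}\big(s|Xu|+\Theta\big).
\]
Integrate in $z$ and use \eqref{Theta2} and the Poincar\'e inequality on $B^Y$. For some $c\in\re$ we obtain
\[
\int_{B^Y}|F-c|\le\frac{C\delta^n}{|E|}\,\mathcal E .
\]
Finally, $d_Y\le\sqrt2\,d_W$, so $w+\frac\delta2D\subset B^Y$ for $w\in B$. By \eqref{Theta},
\[
|u(w)-c|\le\Theta(w)+\frac C{\delta^n}\int_{w+\frac\delta2D}|F-c| .
\]
Integrating over $w\in B$ and using $|\Sigma_z|\le H^n|E|$, we get $\int_B|u-c|\le C\mathcal E$.
\end{proof}

\subsection{Removing the auxiliary fields}
In this subsection $Z=X^\kappa$ is fixed. A nonempty family $\calB$ of $Z$-balls is \emph{hereditary} if, together with $B_Z(x,r)$, it contains every $B_Z(y,s)$ with $y\in B_Z(x,2r)$ and $s\le r/2$.

Let $b:=c_0^2/2$. A \emph{test pair} $(B,f)$ consists of a ball $B\in\calB$ and a Lipschitz function $f:\rn\to[0,1]$ such that both $\{f=0\}\cap B$ and $\{f=1\}\cap B$ have measure at least $b|B|/2$. For a test pair,
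\begin{equation}\label{osc}
\inf_c\int_B|f-c|\ge\frac b2|B| .
\end{equation}
Its \emph{energy} is $r|B|^{-1}\int_{30B}|Zf|$, where $r$ is the radius of $B$. Let $\gamma=\gamma(\calB)$ be the infimum of the energies of all test pairs.

Every ball $B_Z(y,s)$ lies between the open Euclidean balls of radii $\kappa s$ and $2s$ centered at $y$. By the Euclidean Poincar\'e inequality and Lemma \ref{lem:Jerison}, all $Z$-balls have a Poincar\'e constant depending only on $n$ and $\kappa$. Hence $\gamma>0$. Our aim is a lower bound for $\gamma$ that does not depend on $\kappa$.

\begin{lemma}\label{lem:gamma}
If $\calB$ is hereditary and $4B\in\calB$, then $B$ has Poincar\'e constant $C/\gamma$.
\end{lemma}

\begin{proof}
Let $B'$ be a ball centered in $B$ whose radius $r$ is at most that of $B$. Every ball $B_Z(y,s)$ with $y\in B'$ and $s\le2r$ belongs to $\calB$. Let $u$ be Lipschitz with median $0$ on $B'$, and let $t>0$.

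Take $y\in B'$ with $u(y)>t$. The density of $\{u\le t\}$ in $B_Z(y,s)$ is at least $b$ for $s=2r$, and it is zero for small $s$. Let $s$ be the smallest of the radii $2^{1-i}r$, $i\ge0$, for which it is at least $b$. Then $\{u>t\}$ fills at least half of $B_Z(y,s/2)$. So both $\{u\le t\}$ and $\{u>t\}$ have density at least $b$ in $B_Z(y,s)$.

By Vitali's covering lemma and doubling, there are finitely many such balls $B_i$ for which the balls $30B_i\subset61B'$ are disjoint and $|\{u>t\}\cap B'|\le C\sum_i|B_i|$. For small $\varepsilon>0$ the function $\min\{1,(u-t)^+/\varepsilon\}$ forms a test pair with each $B_i$. Therefore
\[
\gamma\,|\{u>t\}\cap B'|\le Cr\,\frac{M(t+\varepsilon)-M(t)}\varepsilon,\qquad M(t):=\int_{61B'\cap\{u\le t\}}|Zu| .
\]
The function $M$ is nondecreasing. Let $\varepsilon\to0$, integrate over $t>0$, and repeat the argument for $-u$. This gives $\gamma\int_{B'}|u|\le Cr\int_{61B'}|Zu|$, and Lemma \ref{lem:Jerison} applies.
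\end{proof}

The next proposition is the only place where the Sobolev inequality is used for more than doubling. It is essential that $\theta$ does not depend on $K$.

\begin{proposition}\label{prop:remove}
There is a structural $\theta\in(0,1/16)$, and for each $K\ge1$ there is $\beta>0$ depending only on $K$ and structural constants, such that the following holds. Let $\calB$ be hereditary and let $(B,f)$, with $B=B_Z(x,r)$, be a test pair of energy at most $2\gamma$. Suppose that there is $P$ with $\|P\|\le1$ such that, for $W:=Z^P$,
\begin{enumerate}
\item[(P1)] $z+200rPD\subset B_Z(z,\theta r)$ for all $z\in100B$;
\item[(P2)] every $W$-ball with center in $4B$ and radius at most $16r$ has Poincar\'e constant $K$;
\item[(P3)] $e(P)r\le\beta$.
\end{enumerate}
Then $\gamma\ge\beta$.
\end{proposition}

\begin{proof}
Put $\varepsilon:=\gamma+e(P)r$. We take $\beta$ small enough that \eqref{thick} and the Convention apply to the $W$-balls below. It then suffices to bound $\varepsilon$ from below in terms of $K$ and structural constants.

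\emph{Step 1: smoothing.} Let $k$ be a smooth even probability density supported in $D$, and put
\[
F(z):=\int f(z+rPw)\,k(w)\,dw .
\]
In the coordinates $(rP)^{-1}z$ this is the convolution $k*f$, and the fields $Z_a$ are $e(P)$-Lipschitz. Since $0\le f\le1$, identity \eqref{comm} gives
\[
|ZF(z)|\le\int|Zf|(z+rPw)\,k(w)\,dw+Ce(P).
\]
By (P1), $21B+rPD\subset30B$. Hence
\begin{equation}\label{gradF}
r\int_{21B}|ZF|\le C\varepsilon|B|,\qquad\text{and also}\qquad r|P\nabla F|\le C\ \text{ on }\rn .
\end{equation}

Cover $B$ by $Z$-balls $B_i$ of radius $\theta r$ whose centers form a maximal $\theta r$-separated subset of $B$. The balls $2B_i$ lie in $2B$ and their overlap is bounded by a structural constant. Since $8B_i\in\calB$, they have Poincar\'e constant $C/\gamma$ by Lemma \ref{lem:gamma}. By (P1), $B_i+rPD\subset2B_i$. As translations preserve measure,
\[
\int_B|F-f|\le2\sum_i\inf_c\int_{2B_i}|f-c|\le\frac{C\theta r}\gamma\int_{2B}|Zf|\le C\theta|B| .
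\]
Fix $\theta$ so that $C\theta\le b/4$. Then \eqref{osc} gives
\begin{equation}\label{oscF}
\inf_c\int_B|F-c|\ge\frac b4|B| .
\end{equation}

\emph{Step 2: Lipschitz truncation with respect to $W$.} Let $G$ be the set of $y\in4B$ such that
\[
r\int_{B_W(y,s)}|ZF|\le|B_W(y,s)|\qquad\forall\,0<s\le16r .
\]
By \eqref{thick} and (P1), all these balls lie in $B_W(x,20r)\subset21B$. Vitali's lemma, doubling for $W$ and \eqref{gradF} give $|4B\setminus G|\le C\varepsilon|B|$.

For $y\in G$, the averages of $|WF|$ over the same balls are at most $C/r$, by the second part of \eqref{gradF}. Given $y,z\in G$, put $t:=d_W(y,z)<8r$. We apply (P2) along the balls $B_W(y,2^{1-i}t)$ and $B_W(z,2^{-i}t)$, $i\ge0$, in the usual telescoping argument \cite[Section 3]{HK}. This gives $|F(y)-F(z)|\le CKt/r$.

By McShane's extension there is $\tilde F:\rn\to[0,1]$ which equals $F$ on $G$ and is $(CK/r)$-Lipschitz for $d_W$. Since $d_W(y,z)\le|y-z|/\kappa$, it is also Lipschitz in the Euclidean sense. Moreover $r|W\tilde F|\le CK$ a.e., and $\nabla\tilde F=\nabla F$ a.e. on $G$. Therefore
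\begin{equation}\label{Lpsmall}
r^p\int_{4B}|Z\tilde F|^p\le(CK)^{p-1}\Big(r\int_G|ZF|+CK|4B\setminus G|\Big)\le CK^p\varepsilon|B| .
\end{equation}

\emph{Step 3: concentration near finitely many values.} Fix a structural integer $N$ with $3/(c_0N)\le b/8$, and divide $[0,1]$ into $N$ closed intervals $L_i$ of length $1/N$. Put
\[
u_i:=\big(1-N\dist(\tilde F,L_i)\big)^+ .
\]
Call $L_i$ \emph{light} if $|\{u_i>0\}\cap4B|\le c_0|8B|$. At each point at most three of the $u_i$ are positive, so all but at most $3/c_0$ of the intervals are light. Let $L$ be the union of the light intervals. Applying Lemma \ref{lem:DG} on $4B$ to the corresponding $u_i$ and using \eqref{Lpsmall}, we find
\[
|\{\tilde F\in L\}\cap2B|\le CK^p\varepsilon|B| .
\]

Define $\chi(t):=|L\cap[0,t]|$. Then $|\chi(t)-t|\le b/8$ on $[0,1]$. The gradient of $\chi\circ\tilde F$ vanishes where $\tilde F\notin L$, and $r|W(\chi\circ\tilde F)|\le CK$ a.e. Since $B\subset B_W(x,r)\subset2B$, condition (P2) gives
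\[
\inf_c\int_B|\chi\circ\tilde F-c|\le Kr\int_{2B}|W(\chi\circ\tilde F)|\le CK^{p+2}\varepsilon|B| .
\]
Also $\int_B|F-\chi\circ\tilde F|\le|B\setminus G|+b|B|/8$. Comparing with \eqref{oscF}, we conclude that $b/8\le CK^{p+2}\varepsilon$.
\end{proof}

\subsection{The induction}
Let $\rho(y):=\dist(y,\rn\setminus U)$ and let $I$ be as in Proposition \ref{prop:FP}. For $0\le j\le2I$ consider the following statement.

\medskip
\noindent\textbf{Statement $(S_j)$:} There are a structural $K_j\ge1$ and a number $\tau_j>0$ such that, for all $0<\kappa\le1$, every ball $B_{X^\kappa}(y,s)$ with $s\le\tau_j\rho(y)$ and $s^{j/2}\le\kappa$ has Poincar\'e constant $K_j$.
\medskip

Statement $(S_0)$ concerns only $\kappa=1$, and it was observed before Lemma \ref{lem:gamma}.

\begin{proof}[Proof that $(S_j)$ implies $(S_{j+1})$]
Since $j<2I$, constants depending on $j$ are structural. Fix $\kappa$ and put $Z:=X^\kappa$. Let
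\[
\calB:=\{B_Z(y,s):0<s\le\tau\rho(y),\ (s/4)^{(j+1)/2}\le\kappa\}.
\]
Here $\tau\le\min\{1/8,\tau_j/100\}$ will be chosen small, independently of $\kappa$. This makes all the radii as small as we wish. The family is hereditary, because $|x-y|\le2d_Z(x,y)$. By Lemma \ref{lem:gamma}, a structural lower bound for $\gamma(\calB)$ gives $(S_{j+1})$ with $\tau_{j+1}=\tau/4$.

Take a test pair $(B,f)$ of energy at most $2\gamma$, with $B=B_Z(x,r)$. If $r^{j/2}\le\kappa$, then $(S_j)$ and \eqref{osc} give $\gamma\ge b/(4K_j)$. So assume $\kappa<r^{j/2}$, and put
\[
\kappa_1:=(32r)^{j/2},\qquad\Delta:=1000\kappa_1r,\qquad T:=T(x,1000r,\Delta).
\]
For small $\tau$ we have
\begin{equation}\label{params}
\kappa\le\kappa_1\le1,\qquad\kappa_1\le Cr^{-1/2}\kappa,\qquad\Delta\le\kappa,\qquad\kappa rD\subset T\subset\Delta D .
\end{equation}
We construct from $T$ a matrix $P$ to which Proposition \ref{prop:remove} applies.

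\emph{Choice of $P$ and condition} (P1). Let $A$ be the constant of Lemma \ref{lem:convex} for $J=j+1$. For small $\tau$ that lemma applies to all $s\le1000r$, since then $s^{j+1}\le(r/4)^{(j+1)/2}\le\kappa$. Put $\theta':=\theta/(4A)$, and for $z\in100B$ let $T_z:=T(z,2\theta'r,\Delta)$. Then $T_z\subset T$ by \eqref{subadd}. By the definition of $T_z$ and Lemma \ref{lem:convex},
\begin{gather*}
B_Z(z,2\theta'r)\cap(z+\Delta D)\subset z+T_z\subset B_Z(z,\theta r),\\
x+T\subset B_Z(z,2000Ar)\cap(x+\Delta D).
\end{gather*}
Lemma \ref{lem:slice} and doubling now give $|T|\le C|T_z|$.

By John's theorem there is an ellipsoid $E$ centered at $0$ with $E\subset T\subset\sqrt nE$. In linear coordinates in which $E=D$, a symmetric convex subset of $T$ with inradius $\iota$ lies in a slab of width $2\iota$, so its volume is at most $C(n)\iota$. It follows that $c_1E\subset T_z$ for all $z\in100B$, with a structural $c_1\in(0,1]$. Define $P$ by
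\[
rPD=\frac{c_1}{1000}\,E .
\]
Then (P1) holds. By \eqref{params}, there is a structural $H_0$ such that
\begin{equation}\label{Pprops}
\|P\|\le\kappa_1,\qquad e(P)r\le Cr^{1/2},\qquad T\subset H_0rPD .
\end{equation}

\emph{Condition} (P2). Let $W:=Z^P$, $y\in B_W(x,20r)$ and $s\le16r$. We verify \eqref{fibre} for the ball $B_W(y,s)$. Let $w,w'\in B_W(y,5s)$ with $|w-w'|\le12\kappa_1s$. By \eqref{thick} and (P1), $w\in B_W(x,100r)\subset101B$. By \eqref{thick} again,
\[
w'-w=v+v',\qquad N_w(v)<10s,\qquad v'\in20sPD,
\]
and hence $|v|\le32\kappa_1s$. Let $l:=\lceil r/s\rceil$, so that $r\le ls\le17r$. Then $|lv|\le\Delta\le\kappa$, and \eqref{subadd} gives
\[
N_x(lv)\le2lN_w(v)+3d_Z(x,w)\le340r+303r\le1000r .
\]
Thus $lv\in T$, and so $v\in H_0sPD$ by \eqref{Pprops}. This proves \eqref{fibre} with $H=H_0+20$.

We have $(2s)^{j/2}\le\kappa_1$, and $2s\le\tau_j\rho(y)$ for small $\tau$. So $(S_j)$ shows that $B_{X^{\kappa_1}}(y,2s)$ has Poincar\'e constant $K_j$. Lemma \ref{lem:transfer} therefore applies to all these balls $B_W(y,s)$. Lemma \ref{lem:Jerison} then gives (P2) with a structural constant $K$.

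\emph{Condition} (P3). Let $\beta$ correspond to this $K$. By \eqref{Pprops}, (P3) holds when $\tau$ is small. Proposition \ref{prop:remove} gives $\gamma\ge\beta$, as required.
\end{proof}

It remains to remove the restriction $s^I\le\kappa$ from $(S_{2I})$. Fix $0<\kappa\le1$, put $Z:=X^\kappa$, and let $\calB$ consist of all $B_Z(y,s)$ with $0<s\le\tau\rho(y)$. Again $\tau$ is small and independent of $\kappa$. Take a test pair of energy at most $2\gamma$, with ball $B_Z(x,r)$. If $r^I\le\kappa$, then $\gamma\ge b/(4K_{2I})$ as before.

Otherwise let $P:=(16r)^I\,\mathrm{Id}$. For small $\tau$ we have $200r(16r)^I\le(\theta r)^I$, so Proposition \ref{prop:FP} gives (P1). The system $Z^P$ has the same distance and the same length of the gradient as $X^{\kappa'}$, where
\[
\kappa':=\big(\kappa^2+(16r)^{2I}\big)^{1/2}\in[(16r)^I,1].
\]
Hence $(S_{2I})$ gives (P2) with $K=K_{2I}$. Since $e(P)=1$, (P3) holds for small $\tau$. By Proposition \ref{prop:remove}, $\gamma$ has a structural lower bound in this case too.

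By Lemma \ref{lem:gamma}, all balls $B_{X^\kappa}(y,s)$ with $s\le\tau\rho(y)/4$ and $0<\kappa\le1$ have one structural Poincar\'e constant. Fix such $y$ and $s$. For small $\kappa$, \eqref{thick} and Proposition \ref{prop:FP} give
\[
B_X(y,s)\subset B_{X^\kappa}(y,s)\subset B_X(y,2s).
\]
So for Lipschitz $u$,
\[
\inf_c\int_{B_X(y,s)}|u-c|\le Cs\int_{B_X(y,2s)}\big(|Xu|+\kappa|\nabla u|\big).
\]
Let $\kappa\to0$ and apply Lemma \ref{lem:Jerison}. Since $\int_B|u-u_B|\le2\inf_c\int_B|u-c|$, this proves \eqref{Poin}. Proposition \ref{prop:FP} is \eqref{FP}, so the proof of Theorem \ref{thm:main} is complete. \qed

\section{Further consequences of Theorem \ref{thm:main}}\label{sec:further}

We return to the setting of Section \ref{sec:intro}. We first combine Theorem \ref{thm:main} with known results, and then show that its hypotheses cannot be relaxed in two natural ways.

\subsection{Isoperimetric and Harnack inequalities}
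For a measurable set $E$, let $P_X(E;B)$ be its $X$-perimeter in $B$. This is the total variation in $B$ of the distribution $(X_1\mathbf 1_E,\dots,X_m\mathbf 1_E)$; see \cite{GN1}. Let $Q:=\sum_iX_iX_i^T$, so that $|Xu|^2=\nabla u^TQ\nabla u$. Weak solutions are understood with respect to the closure of the form $\int|Xu|^2$ on $C^{0,1}_c(\Omega)$, as in \cite{St}.

\begin{definition}
The \emph{parabolic Harnack inequality} holds on $B=B(y,R)$ with constant $C$ if every nonnegative weak solution of $\partial_tu=\dv(Q\nabla u)$ in $(0,4R^2)\times2B$ satisfies
\[
\operatorname*{ess\,sup}_{(R^2,2R^2)\times B}u\le C\operatorname*{ess\,inf}_{(3R^2,4R^2)\times B}u .
\]
\end{definition}

\begin{theorem}\label{thm:equiv}
The following conditions are equivalent. Each is understood on small balls $B=B(y,R)$, with constants independent of the ball.
\begin{enumerate}[(i)]
\item The weak $(p\sigma,p)$-Sobolev inequality holds for some $1\le p<\infty$ and $\sigma>1$.
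\item Doubling holds, and for some $1\le q<\infty$
\begin{equation}\label{qPoin}
\int_B|u-u_B|^q\le CR^q\int_B|Xu|^q\qquad\text{for every Lipschitz }u.
\end{equation}
\item Doubling holds, and \eqref{qPoin} holds for every $1\le q<\infty$.
\item For some $\sigma>1$ and all measurable $E$,
\[
\left(\frac{\min\{|B\cap E|,|B\setminus E|\}}{|B|}\right)^{1/\sigma}\le CR\,\frac{P_X(E;B)}{|B|} .
\]
\item The parabolic Harnack inequality holds.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). Doubling follows from \cite{KMR} or Lemma \ref{lem:DG}, and Theorem \ref{thm:main} gives \eqref{qPoin} for $q=1$. For $q>1$, apply this case to $|u-c|^{q-1}(u-c)$, where $c$ is a median of $u$ on $B$, and use H\"older's inequality. Thus (i) implies (iii), which contains (ii).

The remaining implications are known. Doubling and \eqref{qPoin} imply a $(q\sigma,q)$-Sobolev--Poincar\'e inequality for some $\sigma>1$ \cite[Theorem 5.1]{HK}, and hence (i) with $p=q$. Doubling and \eqref{qPoin} with $q=1$ imply (iv) \cite{GN1}. By the coarea formula for $P_X$ \cite{GN1}, condition (iv) gives the $(\sigma,1)$-Sobolev--Poincar\'e inequality, and hence (i) with $p=1$. Finally, $d$ is the intrinsic metric of the form $\int|Xu|^2$; see \cite[Section 11]{HK}. By Sturm's theorem \cite{St}, (v) is therefore equivalent to doubling together with \eqref{qPoin} for $q=2$.
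\end{proof}

\begin{corollary}\label{cor:PDE}
Let $(\Omega,X)$ satisfy a weak $(p\sigma,p)$-Sobolev inequality for some $1\le p<\infty$ and $\sigma>1$. Let $\mathcal A$ be a measurable symmetric matrix function with $\Lambda^{-1}Q\le\mathcal A\le\Lambda Q$ a.e. Then weak solutions of $\dv(\mathcal A\nabla u)=0$ are locally H\"older continuous in the Euclidean metric. On small balls, nonnegative solutions in $2B$ satisfy $\sup_Bu\le C\inf_Bu$. The H\"older exponent and $C$ depend only on $n,p,\sigma,C_S$ and $\Lambda$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:equiv}, doubling and \eqref{qPoin} with $q=2$ hold with structural constants. By Moser's iteration \cite{St}, they give the Harnack inequality and H\"older continuity with respect to $d$, for every operator whose form is comparable to $\int|Xu|^2$. By \eqref{FP}, $d(x,y)\le|x-y|^{1/I}$ locally.
\end{proof}

\begin{remark}
A nonnegative symmetric matrix function of class $C^{1,1}$ has a locally Lipschitz square root \cite{PS}, whose columns can serve as $X$. So Corollary \ref{cor:PDE} applies to measurable coefficients comparable to any such matrix, provided that its control distance induces the Euclidean topology and \eqref{Sob} holds.
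\end{remark}

\subsection{Lipschitz continuity cannot be weakened to H\"older continuity}
Let $0<\alpha<1$ and $X=|x|^\alpha\frac d{dx}$ on $\re$. That such fields can separate the line is well known; see \cite{ERSZ}. In the variable $t=\operatorname{sgn}(x)|x|^{1-\alpha}/(1-\alpha)$ the field is $d/dt$ and the distance is Euclidean. Lebesgue measure becomes a multiple of $d\mu=|t|^a\,dt$, where $a=\alpha/(1-\alpha)$.

If $\varphi$ has compact support in a ball $B$ of radius $R$, integration away from the origin gives $|\varphi(t)|\le|t|^{-a}\int_B|\varphi'|\,d\mu$. For $1<\sigma<1+1/a$,
\[
\mu(B)\left(\frac1{\mu(B)}\int_B|t|^{-a\sigma}\,d\mu\right)^{1/\sigma}\le CR .
\]
Hence \eqref{Sob} holds for $p=1$. Applying it to $|\varphi|^p$ gives \eqref{Sob} for every $p$.

On the other hand, $u_\varepsilon(x):=\max\{-1,\min\{1,x/\varepsilon\}\}$ tends to $\operatorname{sgn}x$, and $\int|Xu_\varepsilon|^q\le2\varepsilon^{1-q(1-\alpha)}$. So \eqref{qPoin} fails on balls centered at $0$ for all $q<1/(1-\alpha)$, and in particular for $q=1$. If $\alpha>1/2$, then $\operatorname{sgn}x$ is a discontinuous weak solution of $(|x|^{2\alpha}u')'=0$.

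\subsection{The Sobolev inequality cannot be weakened to doubling}
For $k\in\mathbb Z$ let $w(k)$ be the least number of terms $\pm2^i$, $i\ge0$, whose sum is $k$. Let $\phi:\re\to(0,1]$ be the piecewise linear interpolation of $k\mapsto2^{-w(k)}$. Put $a(t):=t^2\phi(1/|t|)$ and $a(0):=0$. The fields
\[
X_1=\partial_1,\qquad X_2=a(x_1)\partial_2
\]
are locally Lipschitz on $\re^2$. With $a^*(t,R):=\max_{|t'-t|\le R}a(t')$ we have
\begin{equation}\label{box}
B(y,R)\subset\{x:|x_1-y_1|<R,\ |x_2-y_2|<Ra^*(y_1,R)\}\subset B(y,4R).
\end{equation}
In particular $d$ induces the Euclidean topology.

We check doubling. Note that $|w(k\pm2^i)-w(k)|\le1$. Suppose that $L\subset L'$ are intervals with $|L'|\le\lambda|L|$. If $|L|>4$, any integer within distance $1$ of $L'$ can be moved into $L$ by at most $C(\lambda)$ steps of a fixed size $2^i\in(|L|/2,|L|]$. If $|L|\le4$, all values of $\phi$ on $L'$ are comparable. In both cases $\sup_{L'}\phi\le C(\lambda)\sup_L\phi$.

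For $|t|\ge4R$ this gives $a^*(t,2R)\le Ca^*(t,R)$, because $1/|t'|$ has bounded distortion on $[t-2R,t+2R]$. For $|t|<4R$, comparison with $\phi(0)=1$ shows that $a^*(t,R)$ and $a^*(t,2R)$ are both comparable to $R^2$. By \eqref{box}, doubling holds.

A shortest representation of $k$ uses distinct exponents. If it has at most $l$ terms and $1\le k\le N$, these exponents are at most $l+\log_2N$. So for each $l$, only $O((\log N)^l)$ integers in $[1,N]$ satisfy $w(k)\le l$. Consequently $\int_0^N\phi=o(N)$ as $N\to\infty$, and $\int_{-R}^Ra=o(R^3)$ as $R\to0$. For $u(x)=x_2$ and $B=B(0,R)$, \eqref{box} now gives
\[
\frac1{|B|}\int_B|u-u_B|\ge cR^3,\qquad\frac R{|B|}\int_B|Xu|=o(R^3).
\]
Thus \eqref{Poin} fails. These Lipschitz fields have the doubling property, but they satisfy none of the conditions of Theorem \ref{thm:equiv}.

\end{document}
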